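\documentclass[12pt]{amsart}
\usepackage{amscd,amssymb}

\newcommand{\A}{\mathbf{A}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sQ}{\mathcal{Q}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\et}{{\operatorname{\acute{e}t}}}
\newcommand{\cont}{{\operatorname{cont}}}
\newcommand{\tors}{{\operatorname{tors}}}
\newcommand{\tr}{{\operatorname{tr}}}
\renewcommand{\hom}{{\operatorname{hom}}}
\newcommand{\AJ}{\operatorname{AJ}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Coker}{\operatorname{Coker}}
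\newcommand{\Griff}{\operatorname{Griff}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Torsion cycles on abelian varieties]{Torsion cycles on abelian varieties over the
algebraic closure of a finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be an abelian variety or a product of curves over $\bar\F_p$, and let $N$ be prime to
$p$. We prove that the cycle class map
\[H^i(X,\Z/N(n))\to H^i_\et(X,\mu_N^{\otimes n})\]
from motivic to \'etale cohomology is surjective for all $i<2n$, which is the largest possible
range. Consequently the $l$-adic Abel--Jacobi map
\[CH^n(X)_\hom\to H^{2n-1}(X,\Z_l(n))\otimes \Q_l/\Z_l\]
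is surjective, already on torsion cycles, in every codimension $n$ and for every prime $l\ne p$.
This solves Schoen's surjectivity problem for all varieties with cohomology of abelian type, and
no conjecture is assumed. The cycles come from a determinantal equation for twisted Fermat
surfaces, pulled back to a product of four Artin--Schreier curves.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}
Let $k$ be the algebraic closure of a finite field of characteristic $p$, $X$ a smooth
projective $k$-variety and $N$ an integer prime to $p$. Motivic cohomology is compared with
\'etale cohomology by the cycle class map
\begin{equation}\label{eqcl}
H^i(X,\Z/N(n))\to H^i_\et(X,\mu_N^{\otimes n}).
\end{equation}
For $i\le n$ this map is bijective, by the theorem of Rost and Voevodsky. For $i>2n$ its source
is zero. For $i=2n$ its source is $CH^n(X)/N$, and surjectivity fails already for divisors on an
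ordinary abelian surface. We determine its image for abelian varieties in the remaining range.

\begin{thm}\label{tmain}
Let $X$ be an abelian variety or a product of smooth projective curves over $k$. Then
\eqref{eqcl} is surjective for all $i<2n$.
\end{thm}

The extreme case $i=2n-1$ is an existence theorem for torsion cycles. Let $l\ne p$ be a prime.
In \cite{sc95,sc99}, Schoen studied the image of the $l$-adic Abel--Jacobi map
\begin{equation}\label{eqaj}
\AJ^n:CH^n(X)_\hom\to H^{2n-1}(X,\Z_l(n))\otimes \Q_l/\Z_l,
\end{equation}
the problem being to show that it is onto. Let us say that $H^i(X,\Q_l)$ is \emph{of abelian
type} if it is spanned by the images of algebraic correspondences from abelian varieties and
products of curves.

\begin{thm}\label{taj}
Let $X$ be a smooth projective $k$-variety such that $H^{2n-1}(X,\Q_l)$ is of abelian type.
Then $\AJ^n$ is surjective, and so is its restriction to the $l$-primary torsion subgroup of
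$CH^n(X)_\hom$.
\end{thm}

This applies, for all $n$ and all $l\ne p$, to abelian varieties, to Fermat hypersurfaces of
degree prime to $p$ \cite{sk}, and to their products. The strong form of the Tate conjecture
predicts that the hypothesis always holds \cite{milne}.

Schoen proved that the Tate conjecture implies the surjectivity of \eqref{eqaj} for almost all
$l$ when $\dim X\le 4$ and $p>2$, and he treated a special class of threefolds without any
conjecture \cite{sc99}. The basic example is $E^3$, where $E$ is the Fermat cubic. From Schoen's
computation of its Griffiths group \cite{sc95}, Kahn deduced that $H^3_\et(E^3,\Z/l^r)$ dies in
the function field when $p\equiv 1$ and $l\equiv -1\pmod 3$, and he asked for a direct proof
\cite[Th.~5.6, Rem.~5.7]{kahn}. That statement is the case $(i,n)=(3,2)$ of Theorem
\ref{tmain} for $E^3$. Scavia and Suzuki recently treated $E^3$ for all $l>3$, also over finite
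fields, and they improved the conditional results \cite{ss}. In characteristic $0$ the analogue
of Theorem \ref{tmain} is false, by work of Bloch--Esnault \cite{be} and of Gabber \cite{ct}.

In \cite{sc95,sc99,ss} the cycles are Tate classes on the fibres of a family. For a general
abelian variety these fibres are hypersurface sections, for which the Tate conjecture is out of
reach. It would therefore not be enough for that method to know the Tate conjecture for $X$
itself. The proof given here uses no case of the conjecture. Its only arithmetic ingredients are
the Chebotarev theorem and the graph of Frobenius on a curve.

The argument has two parts. The Artin--Schreier curve $z^p-z=y^N$ carries a class $\theta$ of
degree $1$ modulo $N$ which is invariant under $\mu_N$. Hence $\theta$ exists on every twist of
the curve by a $\mu_N$-torsor $\chi$ over a base $B$. In \S\ref{scorr} we construct a
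correspondence of codimension $2$ which sends the class $\theta$ of the twist by
$\chi_1-\chi_2+\chi_3$ to the product of the classes $\theta$ of the twists by
$\chi_1,\chi_2,\chi_3$. It exists as soon as a certain cyclic algebra on $B$ splits. Iterating
it, we find that a product of any number of classes $\theta$ is motivic in the expected weight,
provided that the products $\chi_i\cup\chi_j$ vanish in $k(B)$. In \S\ref{scurves} we show that,
over $\bar\F_p$, every class of degree $1$ on a curve is the norm of a class $\theta$ whose twist
$\chi$ satisfies $\chi\times\chi=0$ at the generic point. The two parts are put together in
\S\ref{sproof}.

Several classical ideas enter. Matrix factorisations of diagonal forms by generalised Clifford
algebras are well known, see \cite{bh}. The relation between Gauss and Jacobi sums lies behind
\S\ref{scorr}, as it lies behind the inductive structure of Fermat varieties \cite{sk}. The use
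of a Lefschetz pencil and of Chebotarev's theorem to approximate a given class by a Tate class
is due to Schoen \cite{sc98}.

We also obtain the following consequences for an abelian variety $X$ of dimension $g$ over $k$.
\begin{enumerate}
\item Every class in $H^i_\et(X,\Z/N)$ is supported in codimension $c$ whenever $2c<i$. In
particular it dies in $k(X)$ if $i\ge 3$ (Corollary \ref{cconiv}). The direct proof that Kahn
asked for is in \S\ref{sdirect}.
\item If $X$ is ordinary, its Griffiths group is infinite in every codimension $n$ with
$2\le n\le g-1$ (Corollary \ref{cgriff}).
\item If $X$ satisfies the Tate conjecture, the unramified cohomology group
$H^0(X,\sH^3_\et(\Q_l/\Z_l(2)))$ is finite (Corollary \ref{cnr}).
\end{enumerate}
The limits of the method are discussed in \S\ref{sother}.

\section{Motivic cohomology with finite coefficients}

This section fixes notation and lists the formal properties that we use.

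\subsection{Conventions}
Up to the end of \S\ref{ssurface}, $k$ may be any algebraically closed field of characteristic
$p>0$. Smooth varieties are quasi-projective. It is enough to prove Theorem \ref{tmain} for
prime powers, so we take $N=l^r$ with $l\ne p$ and $r\ge 1$. We fix a generator of $\Z_l(1)$,
hence a primitive $N$-th root of unity $\zeta$, and we omit Tate twists in \'etale cohomology over
$k$. Cohomology written without a weight is \'etale. The Kummer class of a nonzero rational
function $f$ is written $(f)$. On a smooth variety $Y$ it belongs to
$H^1(Y,\Z/N)\subset H^1(k(Y),\Z/N)$ exactly when the divisor of $f$ is divisible by $N$.

We shall need characters of $\F_p$. Put
\[R=(\Z/N)[x]/(1+x+\dots+x^{p-1}),\qquad \psi(a)=x^a,\qquad \bar\psi(a)=x^{-a}\qquad(a\in\F_p).\]
The ring $R$ has a basis over $\Z/N$ containing $1$. For $a\ne 0$ the element $1-\psi(a)$
divides $p$, so it is a unit. If $\F_p$ acts on a variety by automorphisms $\tau_a$, the
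projector $\frac1p\sum_a\psi(-a)\tau_a^*$ cuts out the \emph{$\psi$-part} of its cohomology with
coefficients in $R$, on which $\tau_a^*=\psi(a)$. This projector kills the invariant classes.
Whatever is said about $\psi$ holds for $\bar\psi$ as well.

\subsection{Classes of given weight}
For $Y$ smooth, $H^i(Y,\Z/N(n))$ is Bloch's higher Chow group $CH^n(Y,2n-i;\Z/N)$ \cite{bloch},
and \eqref{eqcl} is the map of Geisser and Levine \cite{gl}; see also \cite[\S\S2--3]{kahn}.

\begin{defn}
We write $M^nH^i(Y,\Z/N)\subset H^i(Y,\Z/N)$ for the image of \eqref{eqcl}, and we put
$M^nH^i(Y,R)=M^nH^i(Y,\Z/N)\otimes R$.
\end{defn}

A class with coefficients in $\Z/N$ which lies in $M^nH^i(Y,R)$ lies in $M^nH^i(Y,\Z/N)$.

\begin{lemma}\label{lformal}
a) We have $M^nH^i\subset M^{n+1}H^i$ and $M^1H^1=H^1$. The class of a cycle of codimension $n$
lies in $M^nH^{2n}$.\\
b) The groups $M^nH^i$ are stable under pull-back, and
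$M^nH^i\cup M^{n'}H^{i'}\subset M^{n+n'}H^{i+i'}$.\\
c) Push-forward by a projective morphism of smooth varieties, of relative dimension $d\in\Z$,
sends $M^nH^i$ into $M^{n-d}H^{i-2d}$.\\
d) A class in $M^nH^i(Y,\Z/N)$ vanishes outside a closed subset of codimension $\ge i-n$.
\end{lemma}

\begin{proof}
The map \eqref{eqcl} extends the usual cycle class. It commutes with pull-backs, products and
push-forward by closed immersions \cite{gl}, hence with all projective push-forwards by the
projective bundle formula. In weight $1$ and degrees $0$ and $1$ it is bijective by Kummer
theory. Multiplication by $\zeta\in H^0(Y,\Z/N(1))$ gives the first inclusion. For d), a cycle of
codimension $n$ on $Y\times\Delta^{2n-i}$ projects to a subset of codimension $\ge i-n$ of $Y$.
\end{proof}

\section{An Artin--Schreier curve and its twists}

\subsection{The class $\theta$}
Let $D^\circ$ be the smooth affine curve $z^p-z=y^N$ and $D$ its smooth completion. It has
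commuting automorphisms
\[\gamma(y,z)=(\zeta y,z),\qquad \tau_a(y,z)=(y,z+a)\quad(a\in\F_p).\]
The map $z:D\to\PP^1$ is a Galois cover with group $G=\langle\gamma\rangle$. It is totally
ramified over $\F_p\cup\{\infty\}$ and \'etale elsewhere. In particular $D-D^\circ$ is a single
point $\infty$, fixed by all these automorphisms. The classes $u_j=(z-j)$, $j\in\F_p$, lie in
$H^1(D,\Z/N)$, and $\tau_a^*u_j=u_{j-a}$. Let $H_\psi$ be the $\psi$-part of $H^1(D,R)$, and put
\[\theta_\psi=\sum_{j\in\F_p}\psi(j)u_j\in H_\psi.\]
The $\psi$-parts of $H^0(D,R)$ and $H^2(D,R)$ are zero.

\begin{lemma}\label{linv}
The $R$-module $H_\psi^G$ is free with basis $\theta_\psi$. The operator
$\partial=\sum_{i=0}^{N-1}i\,(\gamma^*)^i$ maps $H_\psi$ onto $R\theta_\psi$ and vanishes on
$(\gamma^*-1)H_\psi$.
\end{lemma}

\begin{proof}
Let $\A'=\A^1-\F_p$ and let $D'\subset D$ be its preimage, which is a $G$-torsor over $\A'$. Let
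$H'_\psi\supset H_\psi$ be the $\psi$-part of $H^1(D',R)$. As $D'$ is a connected affine curve, its
other cohomology groups have zero $\psi$-part. So the Hochschild--Serre spectral sequence
identifies $H^s(G,H'_\psi)$ with the $\psi$-part of $H^{s+1}(\A',R)$.

The $u_j$ form a basis of $H^1(\A',R)$. For $s=0$ we find that $(H'_\psi)^G$ is free with basis
$\theta_\psi$, which gives the first assertion. For $s=2$ we find $H^2(G,H'_\psi)=0$. Hence
$\theta_\psi=\mathrm N x$ for some $x\in H'_\psi$, where $\mathrm N=\sum_i(\gamma^*)^i$.

Since $N=0$ in $R$, we have $\partial(\gamma^*-1)=(\gamma^*-1)\partial=-\mathrm N$. On $H^1(D,R)$
the operator $\mathrm N$ is zero, because it factors through $H^1(\PP^1,R)$. Thus $\partial$ kills
$(\gamma^*-1)H_\psi$ and maps $H_\psi$ into $H_\psi^G$. Finally, $\gamma$ fixes every point of
$D-D'$, so $(\gamma^*-1)x$ has no residues and lies in $H_\psi$. Its image under $\partial$ is
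$-\theta_\psi$.
\end{proof}

Let $\Delta_{i,a}\subset D\times D$ be the graph of $\gamma^i\tau_a$.

\begin{lemma}\label{lgraph}
There is a unit $\lambda\in R$ such that, for every $a\in\F_p$, the component of
$\sum_{i=0}^{N-1}i\cl(\Delta_{i,a})$ in $H_\psi\otimes H_{\bar\psi}$ is
$\psi(a)\lambda\,\theta_\psi\times\theta_{\bar\psi}$.
\end{lemma}

\begin{proof}
We have $\cl(\Delta_{i,a})=(1\times\tau_{-a})^*\cl(\Delta_{i,0})$ and $\bar\psi(-a)=\psi(a)$, so we
may take $a=0$. Poincar\'e duality identifies $H_{\bar\psi}$ with the dual of $H_\psi$, and
$H_\psi\otimes H_{\bar\psi}$ with $\End(H_\psi)$. The component in question corresponds to
$\pm\partial$. By Lemma \ref{linv} it is $\theta_\psi\times w$, where $w\in H_{\bar\psi}$ is a
surjective $G$-invariant linear form on $H_\psi$. By the same lemma for $\bar\psi$, we have
$w=\lambda\theta_{\bar\psi}$. As $w$ is surjective, $\lambda$ is a unit.
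\end{proof}

\subsection{Twists}\label{stwist}
Let $B$ be a smooth connected variety. By an \emph{$N$-torsion bundle} we mean a line bundle $L$
on $B$ together with an isomorphism $L^{\otimes N}\simeq\sO_B$. The $N$-th power of a section of
$L$ is then a function. The \emph{class} of $L$ is $\chi=(s^N)\in H^1(B,\Z/N)$, where $s$ is any
nonzero rational section.

Let $T(L)\to B$ be the twist of $D$ by the $G$-torsor $\{s\in L\mid s^N=1\}$. It is smooth and
projective over $B$. The complement of its section at infinity is
\[T^\circ(L)=\{(y,z)\in L\times\A^1\mid z^p-z=y^N\}.\]
The group $\F_p$ acts on $T(L)$ over $B$. The divisor of $z-j$ is divisible by $N$, so the same
formulas as before define classes $u_j$ and $\theta_\psi(L)$ in $H^1(T(L),R)$. A closed fibre is
identified with $D$ up to the action of $G$, and $\theta_\psi(L)$ restricts on it to
$\theta_\psi$.

Given three $N$-torsion bundles $L_1,L_2,L_3$, we write
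\[T_{123}=T(L_1)\times_BT(L_2)\times_BT(L_3).\]
We let $\varepsilon$ be the projector for the character $(\psi,\bar\psi,\psi)$ of $\F_p^3$.

\begin{lemma}\label{lfibre}
For $b\in B(k)$, restriction to the fibre $\varepsilon H^3(T_{123},R)\to H^3(D^3,R)$ is
injective.
\end{lemma}

\begin{proof}
Let $q:T_{123}\to B$ be the projection. The sheaves $R^iq_*R$ are locally constant. By the
K\"unneth formula, $\varepsilon R^iq_*R=0$ for $i\ne3$. Therefore
$\varepsilon H^3(T_{123},R)=H^0(B,\varepsilon R^3q_*R)$, and $B$ is connected.
\end{proof}

\section{A correspondence of codimension $2$}\label{scorr}

\subsection{Statement}
Let $L_1,L_2,L_3$ be $N$-torsion bundles on $B$, with classes $\chi_1,\chi_2,\chi_3$. Put
$L_0=L_1\otimes L_2^{-1}\otimes L_3$. A class $Z\in CH^2(T(L_0)\times_BT_{123})$ defines a map
\[Z_*:H^1(T(L_0),R)\to H^3(T_{123},R),\qquad
x\mapsto \mathrm{pr}_{123*}\bigl(\cl(Z)\cup\mathrm{pr}_0^*x\bigr).\]

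\begin{prop}\label{pcorr}
Suppose that $(\chi_2-\chi_1)\cup(\chi_3-\chi_2)=0$ in $H^2(k(B),\Z/N)$. Then there is a class $Z$
such that
\begin{equation}\label{eqcorr}
\varepsilon Z_*\theta_\psi(L_0)=p\lambda\;\theta_\psi(L_1)\cup\theta_{\bar\psi}(L_2)\cup\theta_\psi(L_3),
\end{equation}
where $\lambda$ is the unit of Lemma \ref{lgraph}.
\end{prop}

\subsection{Construction of $Z$}
Put $P=L_2\otimes L_1^{-1}$ and $Q=L_3\otimes L_2^{-1}$, so that
\[L_2=L_1\otimes P,\qquad L_0=L_1\otimes Q,\qquad L_3=L_1\otimes Q\otimes P.\]
Let $\sA=\bigoplus_{0\le i,j<N}Q^{j}\otimes P^{i}$ be the cyclic algebra on $P$ and $Q$. It is
generated by the local sections $\alpha$ of $P$ and $\beta$ of $Q$. The relations are that
$\alpha^N$ and $\beta^N$ are the functions given by the trivialisations, and that
$\beta\alpha=\zeta\alpha\beta$. This is an Azumaya algebra of degree $N$. Its generic fibre is the
symbol algebra of $\chi_2-\chi_1$ and $\chi_3-\chi_2$, which is split by hypothesis. Since $B$ is
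smooth, $\Br(B)$ injects into $\Br(k(B))$. Hence $\sA\simeq\mathcal{E}nd(V)$ for a vector bundle
$V$ of rank $N$ on $B$.

Let
\[U=T^\circ(L_0)\times_BT^\circ(L_1)\times_BT^\circ(L_2)\times_BT^\circ(L_3),\]
with tautological sections $y_i$ of $L_i$ and functions $z_i$. We keep the same names for bundles
pulled back to $U$. Each $L_i$ is a direct summand of $L_1\otimes\sA$. So
\[\Phi=y_1-y_2-y_0+y_3\]
is a section of $L_1\otimes\sA$, that is, a homomorphism $\Phi:V\to L_1\otimes V$ on $U$.

\'Etale locally on $B$, choose generators of $L_1$, $P$ and $Q$ with $N$-th power $1$, and call
the last two $\alpha$ and $\beta$. The $y_i$ become functions, and $V$ has a basis
$(e_i)_{i\in\Z/N}$ with $\alpha e_i=\zeta^{-i}e_i$ and $\beta e_i=e_{i+1}$. Then
$\Phi=y_1-y_2\alpha-y_0\beta+y_3\beta\alpha$ is given by
\begin{equation}\label{eqmatrix}
\Phi e_i=v_ie_i-w_ie_{i+1},\qquad v_i=y_1-\zeta^{-i}y_2,\qquad w_i=y_0-\zeta^{-i}y_3.
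\end{equation}
Put $h=z_1-z_2+z_3-z_0$. Because $z^p-z$ is additive, we get
\begin{equation}\label{eqdet}
\det\Phi=\prod_iv_i-\prod_iw_i=y_1^N-y_2^N-y_0^N+y_3^N=h^p-h.
\end{equation}
The sheaf $\Coker\Phi$ is killed by $h^p-h$. It is thus the direct sum of $p$ sheaves, supported
on the disjoint hypersurfaces $h=a$ for $a\in\F_p$. Let $\sM$ be the summand on which $h=0$. We
take for $Z$ any class on $T(L_0)\times_BT_{123}$ whose restriction to the open subset $U$ is
$-c_2(\sM)$.

\subsection{Computation on a fibre}
Fix $b\in B(k)$ and generators as above at $b$, so that $U_b=(D^\circ)^4$.

\begin{lemma}\label{lchern}
The restriction of $Z$ to $U_b$ is the class of the cycle
\begin{equation}\label{eqcycle}
\sum_{a\in\F_p}\ \sum_{0\le j<i<N}\Delta^{12}_{i,a}\times\Delta^{03}_{j,a},
\end{equation}
where the superscripts give the source and the target of each graph.
\end{lemma}

\begin{proof}
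By \eqref{eqdet}, $\Phi$ is injective on every fibre of $U\to B$. So $\Coker\Phi$ and $\sM$ are
flat over $B$, and $c_2(\sM)$ restricts to $c_2(\sM_b)$.

Let $S\subset U_b$ be the hypersurface $h=0$. By \eqref{eqmatrix}, $\sM_b$ is the $\sO_S$-module
with generators $e_0,\dots,e_{N-1}$, $e_N=e_0$, and relations
\[(\rho_s)\qquad v_se_s=w_se_{s+1}\qquad(0\le s<N).\]
On $S$ we have $\prod v_i=\prod w_i$. The locus in $S$ where this product vanishes is the union of
the sets $v_i=w_j=0$, which have dimension $2$. Outside this locus, $e_0$ is a basis of $\sM_b$.
As $S$ has no embedded components, we get an exact sequence
\[0\to\sO_S\xrightarrow{e_0}\sM_b\to\sQ\to0,\]
with $\sQ$ supported in codimension $2$ in $U_b$. The divisor $S$ is principal, so $\sO_S$ has
class $0$ in $K_0(U_b)$. Therefore $-c_2(\sM_b)=-c_2(\sQ)$, and this is the class of the cycle of
codimension $2$ associated with $\sQ$ \cite[Ex.~15.3.1]{fulton}.

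If two of the $v_i$ vanish at a point of $S$, then $y_1=y_2=0$ and $y_0^N=y_3^N$ there. Such
points form a set of dimension $1$, which we may discard. The same goes for the $w_j$. So we
work in the local ring of a point of $S$ where exactly one $v_i$ and exactly one $w_j$ vanish.

In $\sQ$ we have $e_0=e_N=0$. The relations $(\rho_s)$ for $s<j$ say that $e_1=\dots=e_j=0$, and
those for $s>i$ say that $e_{i+1}=\dots=e_{N-1}=0$. If $i\le j$, it follows that $\sQ=0$. If
$j<i$, the relations for $j<s<i$ say that $e_{j+1},\dots,e_i$ are unit multiples of one another.
The two remaining relations are $w_je_{j+1}=0$ and $v_ie_i=0$. In this case
$\sQ\simeq\sO_S/(v_i,w_j)$.

The subscheme $v_i=0$ of $D^\circ\times D^\circ$ is the disjoint union of the graphs
$\Delta_{i,a}^{12}$, each with multiplicity one. Likewise $w_j=0$ is the union of the
$\Delta^{03}_{j,a'}$. On the product of two such graphs, $h=a'-a$. This gives \eqref{eqcycle}.
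\end{proof}

\begin{proof}[Proof of Proposition \ref{pcorr}]
Both sides of \eqref{eqcorr} lie in $\varepsilon H^3(T_{123},R)$. By Lemma \ref{lfibre}, it is
enough to compare them on the fibre over $b$.

By Lemma \ref{lchern}, the restriction of $Z$ to $D^4$ is the sum of \eqref{eqcycle} and of
cycles $Z'$, each supported on a divisor where one of the four coordinates equals $\infty$. Such a
cycle is invariant under the action of $\F_p$ on that coordinate. If the coordinate is the one
numbered $0$, then $Z'_*\theta_\psi=Z'_*\tau_1^*\theta_\psi=\psi(1)Z'_*\theta_\psi$, so
$Z'_*\theta_\psi=0$. Otherwise $Z'_*\theta_\psi$ is killed by $\varepsilon$. Hence only
\eqref{eqcycle} contributes.

The correspondence $\Delta^{03}_{j,a}$ sends $\theta_\psi$ to
$(\gamma^j\tau_a)_*\theta_\psi=\psi(-a)\theta_\psi$, independently of $j$. For given $i$ there are
$i$ values of $j$. So the left side of \eqref{eqcorr} restricts to
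\[\varepsilon\sum_{a\in\F_p}\psi(-a)\Bigl(\sum_{i=0}^{N-1}i\cl(\Delta_{i,a})\Bigr)\times\theta_\psi.\]
By Lemma \ref{lgraph}, this is $p\lambda\,\theta_\psi\times\theta_{\bar\psi}\times\theta_\psi$.
\end{proof}

\subsection{Products of any length}
Put $\psi_i=\psi$ for odd $i$ and $\psi_i=\bar\psi$ for even $i$.

\begin{thm}\label{tprod}
Let $L_1,\dots,L_m$ ($m\ge1$) be $N$-torsion bundles on $B$, whose classes satisfy
$\chi_i\cup\chi_j=0$ in $H^2(k(B),\Z/N)$ for all $i,j$. Then
\[\theta_{\psi_1}(L_1)\cup\dots\cup\theta_{\psi_m}(L_m)\in
M^{\lfloor m/2\rfloor+1}H^m\bigl(T(L_1)\times_B\dots\times_BT(L_m),R\bigr).\]
\end{thm}

\begin{proof}
For $m\le2$ this follows from Lemma \ref{lformal} a), b). Let $m\ge3$. Put
\[B'=T(L_4)\times_B\dots\times_BT(L_m),\qquad
\xi=\theta_{\psi_4}(L_4)\cup\dots\cup\theta_{\psi_m}(L_m),\]
with $B'=B$ and $\xi=1$ if $m=3$. The $m-2$ bundles $L_0,L_4,\dots,L_m$ satisfy the hypothesis. By
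induction, the class $\theta_\psi(L_0)\cup\xi$ on $T(L_0)\times_BB'$ lies in
$M^{\lfloor m/2\rfloor}H^{m-2}$.

Let $Z'$ be the pull-back to $T(L_0)\times_BT_{123}\times_BB'$ of the class $Z$ of Proposition
\ref{pcorr}. By base change and the projection formula,
\[\varepsilon Z'_*\bigl(\theta_\psi(L_0)\cup\xi\bigr)
=p\lambda\;\theta_\psi(L_1)\cup\theta_{\bar\psi}(L_2)\cup\theta_\psi(L_3)\cup\xi.\]
The operator $Z'_*$ consists of a pull-back, a product with a cycle of codimension $2$ and a
push-forward of relative dimension $1$. The projector $\varepsilon$ is a linear combination of
pull-backs. By Lemma \ref{lformal}, $\varepsilon Z'_*$ sends $M^n$ into $M^{n+1}$. As $p\lambda$ is
a unit, the theorem follows.
\end{proof}

\section{Curves over the algebraic closure of a finite field}\label{scurves}

\subsection{Statement}
Let $C$ be a smooth projective connected curve and $c\in H^1(C,\Z/N)$. Put $n_0=1$, $n_1=-1$, and
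$n_j=0$ for the other $j\in\F_p\cup\{\infty\}$. A rational function $z$ on a smooth variety will be
called \emph{admissible} if it is nonconstant on every component and the divisor of $z-j$ is
divisible by $N$ for all $j\in\F_p$. We then put
\[u_j=(z-j),\qquad\chi=\sum_{j\in\F_p}u_j=(z^p-z).\]

\begin{prop}\label{pcurve}
Suppose that $k=\bar\F_p$. There are a smooth projective connected curve $\Gamma$, a finite
morphism $\pi:\Gamma\to C$ and an admissible function $z$ on $\Gamma$ such that
\begin{enumerate}
\item[(i)] $\pi_*u_j=n_jc$ for all $j\in\F_p$;
\item[(ii)] $\chi\times\chi$ vanishes in $H^2(k(\Gamma\times\Gamma),\Z/N)$.
\end{enumerate}
\end{prop}

We first achieve (i). We then move the curve in a family with large monodromy, and find a member
which satisfies (ii).

\subsection{A first curve}

\begin{lemma}\label{lfirst}
There are a smooth projective curve $\Gamma_0$, possibly disconnected, a finite morphism
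$\Gamma_0\to C$ and an admissible function $z$ on $\Gamma_0$ which satisfy {\rm(i)}.
\end{lemma}

\begin{proof}
Let $\eta$ be an $N$-torsion bundle on $C$ with class $c$, and let $\sE$ be a line bundle of
large degree. For each $j\in\F_p\cup\{\infty\}$, choose a nonzero section $A_j$ of
$\sE\otimes\eta^{n_j}$, and a section $B_j$ of $\sE^N$ having no zero in common with $A_j$. Note
that $A_j^N$ is a section of $\sE^N$. By Hermite interpolation there is a polynomial
$F(z)=\sum_{i=0}^{2p+1}F_iz^i$, with coefficients in $H^0(C,\sE^N)$, such that
\[F(j)=A_j^N,\quad F'(j)=B_j\quad(j\in\F_p),\qquad F_{2p+1}=A_\infty^N,\quad F_{2p}=B_\infty.\]
Let $\Sigma\subset C\times\PP^1$ be the divisor of $F$, viewed as a section of
$\sE^N\boxtimes\sO(2p+1)$.

Let $j\in\F_p$ and $(x,j)\in\Sigma$. Then $A_j(x)=0$, so $B_j(x)\ne0$. Near this point the equation
of $\Sigma$ reads $A_j^N+(z-j)\cdot\text{unit}=0$. Thus $\Sigma$ is \'etale over $C$ there, and the
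order of $z-j$ is divisible by $N$. The same holds for $1/z$ at the points $(x,\infty)$.

It follows that $\Sigma$ contains no fibre $\{x\}\times\PP^1$. It also follows that a component on
which $z$ is nonconstant has multiplicity one, since it meets $z=0$. There is such a component,
because $A_0$ has a zero. The other components are of the form $C\times\{a\}$ with
$a\notin\F_p\cup\{\infty\}$.

Let $\Gamma_0$ be the normalisation of the union of the components on which $z$ is nonconstant.
Then $z$ is admissible on $\Gamma_0$. Up to a nonzero constant, the norm of $z-j$ down to $C$ is
$F(j)/F_{2p+1}=(A_j/A_\infty)^N$. Its Kummer class is $n_jc$.
\end{proof}

\subsection{A surface through this curve}\label{ssurface}
The next lemma is a variant of the Godeaux--Serre construction \cite{serre}.

\begin{lemma}\label{lsurface}
The curve $\Gamma_0$ lies on a smooth projective connected surface $Y$ with the following
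properties.\\
a) The map $\Gamma_0\to C$ extends to $f:Y\to C$, and $z$ extends to a morphism $Y\to\PP^1$ which is
admissible.\\
b) The map $f^*$ on $H^1$ is bijective with coefficients $\Q_l$ and injective with coefficients
$\Z/l$.
\end{lemma}

\begin{proof}
Let $\sF\to\PP^1$ be the smooth connected Galois cover, with group $\Pi=\mu_N^p$, obtained by
extracting $N$-th roots of all the $z-j$, $j\in\F_p$. As $z$ is admissible, the normalisation
$\tilde\Gamma_0$ of $\Gamma_0\times_{\PP^1}\sF$ is a $\Pi$-torsor over $\Gamma_0$. Embed it
equivariantly in a projective space $\PP$ with a linear action of $\Pi$. After adding copies of
the regular representation, we may assume that every nontrivial element of $\Pi$ has a fixed
locus of codimension $\ge3$ in $\PP$. Put
\[\tilde\sX=\sF\times\PP\times C,\qquad\sX=\tilde\sX/\Pi,\qquad d=\dim\sX.\]
The variety $\sX$ is projective. Let $\sX'\subset\sX$ be the quotient of the locus where $\Pi$ acts
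freely. It is smooth, its complement has dimension $\le d-3$, and it contains $\Gamma_0$ as a
closed subscheme.

Let $Y$ be the intersection of $d-2$ general hypersurfaces of large degree in $\sX$ containing
$\Gamma_0$. For dimension reasons $Y\subset\sX'$. By Bertini's theorem for hypersurfaces containing
a smooth curve \cite{ka}, $Y$ is a smooth surface. The projections to $C$ and to $\sF/\Pi=\PP^1$
give $f$ and $z$. The preimage $\tilde Y\subset\tilde\sX$ is \'etale over $Y$, and $z-j$ is an $N$-th
power on it. This gives a).

The complement of $\tilde Y$ in $\tilde\sX$ is smooth of dimension $d$ and is a union of $d-2$
affine open subsets. Its cohomology therefore vanishes in degrees $>2d-3$, and its cohomology
with compact supports vanishes in degrees $\le2$. Hence $\tilde Y$ is connected, and
\[H^1(\tilde Y,\Lambda)=H^1(\sF,\Lambda)\oplus H^1(C,\Lambda)\qquad(\Lambda=\Z/l,\ \Q_l).\]
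This proves the injectivity in b). For the bijectivity, take invariants under $\Pi$ and use
$H^1(\sF,\Q_l)^\Pi=H^1(\PP^1,\Q_l)=0$.
\end{proof}

\subsection{Proof of Proposition \ref{pcurve}}\label{scheb}
From now on $k=\bar\F_p$. Choose a line bundle $\sE$ on $Y$ such that
$\sE'=\sO(\Gamma_0)\otimes\sE^N$ is very ample. Choose a Lefschetz pencil in the linear system of
$(\sE')^{N+1}$ \cite[XVII, 2.5]{sga7}, and let $(Y_t)_{t\in\mathcal U}$ be its smooth members. They
are connected. Being ample, they are not contracted by $f$ or by $z$. So $\pi_t=f|_{Y_t}$ is finite,
and $z$ is admissible on $Y_t$. We have $\cl(Y_t)=\cl(\Gamma_0)$ in $H^2(Y,\Z/N)$, whence
\[\pi_{t*}(u_j|_{Y_t})=f_*\bigl(u_j\cup\cl(Y_t)\bigr)=f_*\bigl(u_j\cup\cl(\Gamma_0)\bigr)=n_jc.\]
Thus every $Y_t$ satisfies (i). Since $\sum n_j=0$, we also have $\pi_{t*}(\chi|_{Y_t})=0$.

Fix $t_0\in\mathcal U(k)$. Put $H=H^1(Y_{t_0},\Z_l)$ and $H_v=\Ker(\pi_{t_0*})\subset H$. By Lemma
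\ref{lsurface} b) and the weak Lefschetz theorem, $\pi_{t_0}^*$ is injective modulo $l$. By duality
we get an exact sequence of free $\Z_l$-modules
\[0\to H_v\to H\to H^1(C,\Z_l)\to0.\]
So $\chi|_{Y_{t_0}}$ is the reduction modulo $N$ of an element $\tilde\chi\in H_v$. Define
$\nu\in\End(H)$ by $\nu(x)=\langle x,\tilde\chi\rangle\tilde\chi$.

By Lemma \ref{lsurface} b) again, $H_v\otimes\Q_l$ is the orthogonal complement of $H^1(Y,\Q_l)$.
It is therefore the space of vanishing cycles of the pencil. It is nondegenerate, because
$\pi_{t_0*}\pi_{t_0}^*$ is multiplication by the degree. The geometric monodromy group acts
trivially on $H^1(Y,\Q_l)$, and its image in $\operatorname{Sp}(H_v\otimes\Q_l)$ is open by the
theorem of Kazhdan and Margulis \cite[Th.~5.10]{deligne}. Hence it contains the transvection
$1+l^s\nu$ for some $s\ge0$.

Choose a finite field $k_0$ containing $\zeta$ over which $Y$, the pencil and the torsor $\chi$ are
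defined. Let $\mathcal U_0$ be the resulting model of $\mathcal U$. Parallel transport on
$\mathcal U_0$ respects the class $\chi$, and it respects the cup product modulo $N$. We apply the
Chebotarev theorem to the action of $\pi_1(\mathcal U_0)$ on $H/l^sN$. It gives a closed point of
$\mathcal U_0$ whose geometric Frobenius, for a suitable path, acts as $1+l^s\nu$ modulo $l^sN$.
Let $t\in\mathcal U(k)$ lie over this point, let $\Gamma=Y_t$, and let $\phi$ be the Frobenius
endomorphism of $\Gamma$ relative to the residue field of the point. On $H^1(\Gamma,\Z_l)$ we then
have
\[\phi^*=1+l^s\nu',\qquad\nu'(x)\equiv\langle x,\chi\rangle\chi\pmod N.\]

By duality, $\nu'$ corresponds to a class
$\xi\in H^1(\Gamma,\Z_l)^{\otimes2}\subset H^2(\Gamma\times\Gamma,\Z_l)$, whose reduction modulo $N$
is $\pm\chi\times\chi$. The class $l^s\xi$ is that of a divisor: it is the graph of $\phi$ minus the
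diagonal, corrected by a multiple of a fibre. But the cokernel of
\[\Pic(\Gamma\times\Gamma)\otimes\Z_l\to H^2(\Gamma\times\Gamma,\Z_l)\]
is the Tate module of the Brauer group, by the Kummer sequence, and so it has no torsion. Hence
$\xi$ is itself in the image. It follows that $\chi\times\chi$ is the class of a divisor modulo $N$,
which gives (ii).\qed

\section{Abelian varieties and products of curves}

In this section $k=\bar\F_p$.

\subsection{Proof of Theorem \ref{tmain}}\label{sproof}
By Lemma \ref{lformal} a), we must show that
\begin{equation}\label{eqgoal}
H^i(X,\Z/N)=M^{\lfloor i/2\rfloor+1}H^i(X,\Z/N)\quad\text{for all }i.
\end{equation}

\begin{prop}\label{pext}
Let $C_1,\dots,C_m$ ($m\ge1$) be smooth projective connected curves, and let
$c_i\in H^1(C_i,\Z/N)$. Then $c_1\times\dots\times c_m$ lies in
$M^{\lfloor m/2\rfloor+1}H^m(C_1\times\dots\times C_m,\Z/N)$.
\end{prop}

\begin{proof}
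Let $C\subset\prod C_i$ be a smooth connected curve cut out by hyperplanes, with projections
$q_i:C\to C_i$. By the weak Lefschetz theorem, $\bigoplus H^1(C_i,\Z/N)\to H^1(C,\Z/N)$ is
injective. By duality there is a class $c\in H^1(C,\Z/N)$ with $q_{i*}c=c_i$ for all $i$. The
push-forward of $c^{\times m}$ by $\prod q_i$ is $c_1\times\dots\times c_m$. So it is enough to treat
the class $c^{\times m}$ on $C^m$.

Take $\Gamma,\pi,z$ as in Proposition \ref{pcurve}. The divisor of $z^p-z$ is divisible by $N$.
Hence there is an $N$-torsion bundle $L$ on $\Gamma$, of class $\chi$, with a rational section $y$
such that $y^N=z^p-z$. The pair $(y,z)$ is a rational section of $T(L)$. By properness it extends
to a section $\sigma:\Gamma\to T(L)$. By (i),
\begin{equation}\label{eqnorm}
\pi_*\sigma^*\theta_\psi(L)=\sum_j\psi(j)\,\pi_*u_j=(1-\psi(1))\,c,
\end{equation}
and similarly for $\bar\psi$.

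Let $B=\Gamma^m$ and $L_i=\mathrm{pr}_i^*L$. The products $\chi_i\cup\chi_j$ vanish in
$H^2(k(B),\Z/N)$. For $i\ne j$ this is (ii), and for $i=j$ it holds because
$H^2(k(\Gamma),\Z/N)=0$. Thus Theorem \ref{tprod} applies. We pull its class back by the section
$\sigma^m$ and push it forward by $\pi^m:\Gamma^m\to C^m$. By \eqref{eqnorm}, the result is
$c^{\times m}$ times a unit of $R$. Lemma \ref{lformal} b), c) concludes the proof.
\end{proof}

Let $X$ be a product of curves, which we may assume connected. By the K\"unneth formula,
$H^i(X,\Z/N)$ is spanned by products of $m$ classes of degree $1$ and $e$ classes of points, coming
from distinct factors, with $m+2e=i$. By Proposition \ref{pext} and Lemma \ref{lformal}, such a
product lies in $M^n$ for $n=\lfloor m/2\rfloor+1+e=\lfloor i/2\rfloor+1$. This proves
\eqref{eqgoal} for $X$.

Now let $X$ be an abelian variety of dimension $g$, and put $m=2g-i$. For $m=0$ the group
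$H^i(X,\Z/N)$ is spanned by the class of a point, so assume $m\ge1$. Let $C\subset X$ be a smooth
connected curve cut out by hyperplanes, and let $\mu:C^m\to X$ be the sum map. The restriction
$H^1(X,\Z/N)\to H^1(C,\Z/N)$ is injective. It is split, since free $\Z/N$-modules are injective. The
composite
\[\Lambda^mH^1(X,\Z/N)=H^m(X,\Z/N)\xrightarrow{\mu^*}H^m(C^m,\Z/N)\to H^1(C,\Z/N)^{\otimes m}\]
is antisymmetrisation followed by restriction, so it is injective. By duality,
$\mu_*:H^m(C^m,\Z/N)\to H^{i}(X,\Z/N)$ is surjective. By the case of $C^m$ and Lemma
\ref{lformal} c), its image lies in $M^n$ for
\[n=\lfloor m/2\rfloor+1+(g-m)=\lfloor i/2\rfloor+1.\]
This proves \eqref{eqgoal}, and with it Theorem \ref{tmain}.\qed

\subsection{Proof of Theorem \ref{taj}}
We recall the definition of \eqref{eqaj}, see \cite[\S1]{sc99}. Let $H$ be
$H^{2n-1}(X,\Z_l(n))$ modulo torsion. A cycle whose class in $H^{2n}(X,\Z_l(n))$ is zero is defined
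on a model $X_1$ of $X$ over a finite field $k_1$. By the Hochschild--Serre spectral sequence, its
class in $H^{2n}_\cont(X_1,\Z_l(n))$ gives an element of $H^1(k_1,H)$. By the Weil conjectures, the
boundary map $H^0(k_1,H\otimes\Q_l/\Z_l)\to H^1(k_1,H)$ is bijective. The resulting element of
$H\otimes\Q_l/\Z_l$ is the value of $\AJ^n$. This construction commutes with correspondences.

Suppose first that $X$ is an abelian variety or a product of curves, so that its cohomology has
no torsion. Let $x\in H$ and $N=l^r$. By Theorem \ref{tmain}, the reduction of $x$ modulo $N$ is the
class of some $y\in H^{2n-1}(X,\Z/N(n))$. We may assume that $y$ is defined on $X_1$. Let
$w\in CH^n(X_1)$ be its Bockstein, which is killed by $N$.

The $l$-adic cycle class comes from a morphism of complexes which induces \eqref{eqcl} modulo $N$
\cite[\S3.1]{kahn}. It therefore commutes with Bocksteins. So
$\cl(w)\in H^{2n}_\cont(X_1,\Z_l(n))$ is the Bockstein of $\cl(y)$. It vanishes on $X$, being a
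torsion class. Its image in $H^1(k_1,H)$ is, up to sign, the boundary of the class of $x$ in
$H^0(k_1,H/N)$. Hence $\AJ^n(w)=\pm x\otimes\frac1N$, and the theorem holds for $X$.

In general, the hypothesis gives finitely many correspondences from such varieties $X_\alpha$ for
which
\[\bigoplus_\alpha H^{2n_\alpha-1}(X_\alpha,\Z_l(n_\alpha))\to H\]
has finite cokernel. This map becomes surjective after tensoring with $\Q_l/\Z_l$. The
correspondences send homologically trivial $l$-primary torsion cycles to cycles of the same kind,
so the theorem for $X$ follows from the theorem for the $X_\alpha$.\qed

\subsection{Coniveau, Griffiths groups and unramified cohomology}

\begin{cor}\label{cconiv}
Let $X$ be an abelian variety or a product of smooth projective curves. If $2c<i$, every class in
$H^i(X,\Z/N)$ vanishes outside a closed subset of codimension $\ge c$.
\end{cor}

\begin{proof}
Apply Theorem \ref{tmain} with $n=i-c$, and then Lemma \ref{lformal} d).
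\end{proof}

Let $\Griff^n(X)$ be the quotient of $CH^n(X)_\hom$ by algebraic equivalence. Let
$H_a\subset H^{2n-1}(X,\Q_l(n))$ be the span of the images of the groups $H^1(C,\Q_l(1))$ under all
correspondences from curves $C$.

\begin{cor}\label{cgriff}
Under the hypothesis of Theorem \ref{taj}, the group $\Griff^n(X)$ has $(\Q_l/\Z_l)^t$ as a
quotient, where $t$ is the codimension of $H_a$. For an ordinary abelian variety of dimension $g$,
\[t\ge\binom{2g}{2n-1}-2\binom gn\binom g{n-1},\]
and this number is positive for $2\le n\le g-1$.
\end{cor}

\begin{proof}
Algebraically trivial cycles come by correspondences from divisors of degree $0$ on curves. So
$\AJ^n$ maps them into $(H\cap H_a)\otimes\Q_l/\Z_l$, and the first assertion follows from Theorem
\ref{taj}. On the untwisted space $H_a(-n)$, the eigenvalues of Frobenius have $p$-adic slopes in
$[n-1,n]$. If $X$ is an ordinary abelian variety, the slopes on $H^{2n-1}=\Lambda^{2n-1}H^1$ are
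integers, and the slope $s$ has multiplicity $\binom gs\binom g{2n-1-s}$. This gives the bound. The
slope $n+1$ occurs when $2\le n\le g-1$.
\end{proof}

For ordinary abelian threefolds, Gordon and Joshi had deduced $\Griff^2(X)\ne0$ from the Tate
conjecture for surfaces \cite{gj}.

In codimension $2$ we can combine our results with those of \cite{kahn}, whose notation we
follow. Thus $H^3_\tr$ is the quotient of $H^3$ by the first step of the coniveau filtration, and
$\Griff^2(X,\Z_l)$ is the $l$-adic Griffiths group.

\begin{cor}\label{cnr}
Let $X$ be an abelian variety over $k$ whose models over finite fields satisfy the Tate
conjecture. Then $H^0(X,\sH^3_\et(\Q_l/\Z_l(2)))$ is finite, and it is isomorphic to the torsion
subgroup of the cokernel of $CH^2(X)\otimes\Z_l\to H^4(X,\Z_l(2))$. Moreover
\[\Griff^2(X,\Z_l)\simeq H^3_\tr(X,\Z_l(2))\otimes\Q_l/\Z_l.\]
\end{cor}

\begin{proof}
By \cite[Prop.~5.5]{kahn}, the finiteness and the last isomorphism hold for such an $X$ as soon as
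$H^3(X,\Z/l^r)\to H^3(k(X),\Z/l^r)$ is zero for all $r$. This is so by Corollary \ref{cconiv}. By
\cite[Th.~1.1]{kahn}, the unramified group surjects onto the torsion of the cokernel, with
divisible kernel. This kernel is finite, hence zero.
\end{proof}

According to the recent preprint \cite{openai}, every abelian variety over a finite field
satisfies the Tate conjecture, so that the hypothesis of Corollary \ref{cnr} is always met. No
other statement in this paper is affected by that result.

\subsection{A direct proof in degree $3$}\label{sdirect}
The vanishing of triple products in the function field, which is the subject of
\cite[Rem.~5.7]{kahn}, does not require \S\ref{scorr}. For a function $z$, write
$\theta(z)=\sum_j\psi(j)(z-j)$, and put $t_i=z_i^p-z_i$. In $H^2(k(z_1,z_2),R)$ we have the
following analogue of the relation between Gauss and Jacobi sums:
\begin{equation}\label{eqgauss}
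\theta(z_1)\cup\theta(z_2)=(t_1/t_2)\cup\theta(z_1+z_2).
\end{equation}
Indeed, for $j\in\F_p$, both sides have residue $\psi(j)\theta(z_2)$ along $z_1=j$ and residue
$-\psi(j)\theta(z_1)$ along $z_2=j$. Along $z_1+z_2=j$ we have $t_1/t_2=-1$, so both residues are
zero. The difference of the two sides is thus unramified on $\A^2$, and it vanishes. We apply
\eqref{eqgauss} twice and use the Steinberg relation $(t_1/t_2)\cup(1+t_1/t_2)=0$. This gives
\[\theta(z_1)\cup\theta(z_2)\cup\theta(z_3)=(t_1/t_2)\cup(t_2/t_3)\cup\theta(z_1+z_2+z_3).\]
Now pull back to $k(\Gamma^3)$, with $\Gamma$ as in Proposition \ref{pcurve}. The first two factors on
the right become $(\chi_1-\chi_2)\cup(\chi_2-\chi_3)$, which is zero. By \eqref{eqnorm}, the norm of
the left side down to $k(C^3)$ is a unit times $c\times c\times c$. So this class is zero. The case of
three different classes follows as in the proof of Proposition \ref{pext}.

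\subsection{Other fields and other varieties}\label{sother}
In the proof of Theorem \ref{tmain}, the assumption that $k$ is algebraic over $\F_p$ is used only
in \S\ref{scheb}. There we have no control of the degree of the closed point given by the
Chebotarev theorem. For this reason we do not obtain the surjectivity of the Abel--Jacobi map over
a given finite field. The method says nothing about the kernel of \eqref{eqcl}, or about
coefficients divisible by $p$. Finally, Proposition \ref{pcurve} uses the Frobenius endomorphism
of a curve, and we know no substitute for a curve which varies in a family. So this paper does not
settle the question of Colliot-Th\'el\`ene and Kahn \cite[Question~5.4]{ctk} on the unramified
cohomology of arbitrary threefolds over finite fields.

\end{document}
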